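# Regularity, particle trajectories and segregation in fourth-order aggregation-diffusion equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a regularity theory, valid in any dimension, for the thin-film equation with linear mobility and for its Cahn–Hilliard-type variant with backward degenerate diffusion. Every weak solution is smooth and positive on an open set that carries the whole mass at each positive time, and its singular set has parabolic codimension at least four. No energy or entropy inequality is assumed. For diffusion exponents $m\ge 3/2$, and for the pure thin-film equation, we also prove that weak solutions are strong. They are transported by a unique flow whose trajectories never meet each other, the singular set or the vacuum. We apply this to a two-species model of cell adhesion. Sharp segregation can be lost whenever the fourth-order matrix is positive definite, while it persists for all times in a degenerate regime that includes cell sorting.

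## 1. Introduction

This paper concerns non-negative solutions on $\mathbb R^d$ of

$$\partial_t\rho=-\operatorname{div}(\rho\nabla\Delta\rho)-\chi\Delta\rho^m,\qquad 1\le m\le m_c:=2+\tfrac2d, \tag{1.1}$$

and of the system

$$\begin{aligned}\partial_t\rho&=-\operatorname{div}\big(\rho\nabla(\kappa\Delta\rho+\alpha\Delta\eta+\beta\rho+\omega\eta)\big),\\ \partial_t\eta&=-\operatorname{div}\big(\eta\nabla(\alpha\Delta\rho+\Delta\eta+\omega\rho+\eta)\big),\end{aligned}\qquad A=\begin{pmatrix}\kappa&\alpha\\ \alpha&1\end{pmatrix}. \tag{1.2}$$

For $\chi=0$, equation (1.1) is the thin-film equation with linear mobility. For $\chi>0$ it is a long-wave unstable model [4]. System (1.2) describes cell-cell adhesion [19].

Carrillo, Esposito, Falcó and Fernández-Jiménez [10] constructed weak solutions to both problems as Wasserstein gradient flows, assuming for (1.2) that $A$ is positive definite. They asked whether, for specific parameters, the two species remain sharply segregated along the evolution.

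This is a question about trajectories. Formally, (1.1) is a continuity equation with velocity

$$v=\nabla\Delta\rho+\chi m\rho^{m-2}\nabla\rho. \tag{1.3}$$

Weak solutions have two derivatives. The velocity involves three, and a theory of flows [13, 15] requires control of a fourth. Our aim is to close this gap.

In one dimension, weak solutions are continuous, and smooth where positive [3]. In higher dimensions the existence theory [14, 18, 25] provides Sobolev bounds, and smoothness is known near special solutions [23, 29]. For $d=2$, Hölder continuity of energy-dissipating solutions was obtained in [12] for a range of mobilities. For $d\ge3$ we know of no result showing that a general weak solution is continuous anywhere. Partial regularity in the sense of Caffarelli, Kohn and Nirenberg [9] is available for some non-degenerate fourth-order models, such as the surface growth equation [26].

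Segregation is much better understood for second-order systems. It was proved in one dimension in [5], and in any dimension by Jacobs [22], who built Lagrangian flows for the porous medium equation from Aronson–Bénilan-type estimates. With independent drifts, segregated solutions exist in one dimension [28], but weak solutions need not be unique [11, 17]. No Aronson–Bénilan estimate is available for (1.1). Theorem 2.2 below provides a substitute.

The proof has three steps.

1. Non-negativity alone controls the commutators produced by mollification with an exponential kernel. Hence every weak solution satisfies a local entropy inequality.
2. This leads to an $\varepsilon$-regularity theorem whose smallness condition involves $D^2\rho$ in $L^q$ for some $q<2$.
3. Because $q<2$, the maximal function associated with that condition is square integrable. Its square bounds $\partial_t\rho$ and $\rho\nabla v$ pointwise.

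Several ideas come from elsewhere. Renormalisation by mollification is due to DiPerna and Lions [15]. The blow-up argument for excess decay is classical [20], and was combined with relative entropies for cross-diffusion systems in [8]. Vasseur [31] converted $\varepsilon$-regularity into higher derivative bounds for the Navier–Stokes equations by means of maximal functions. Our estimate for pairs of trajectories follows Crippa and De Lellis [13].

Some questions remain open. We do not know whether singular points actually occur. We do not address uniqueness for (1.1): the flow is unique once $\rho$ is given. For singular $A$, we treat only $\kappa=\alpha=\beta=1$ and $\omega\le1$.

Section 2 contains the statements and the tools. The entropy inequality is proved in Section 3 and the $\varepsilon$-regularity theorem in Section 4. Section 5 derives partial and strong regularity, and Section 6 constructs the flow. Section 7 treats solutions with finite dissipation, and Section 8 the system.

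## 2. Main results and preliminaries

Throughout, $d\ge1$, $\chi\in\mathbb R$ and $\Omega_T=(0,T)\times\mathbb R^d$. We use the notion of solution of [10], without normalising the mass.

**Definition 2.1 (Weak solution).** A weak solution of (1.1) on $[0,T]$ is a narrowly continuous curve of non-negative densities with
$$\rho\in L^\infty(0,T;L^1\cap H^1(\mathbb R^d))\cap L^2(0,T;H^2(\mathbb R^d))$$
such that, for all $\varphi\in C_c^\infty(\mathbb R^d)$,

$$\frac{d}{dt}\int\varphi\rho=-\int\big[(\rho\Delta\rho+\chi\rho^m)\Delta\varphi+\Delta\rho\,\nabla\rho\cdot\nabla\varphi\big]\quad\text{in }\mathcal D'(0,T). \tag{2.1}$$

We write $\rho_0=\rho(0)$, denote by $\langle w\rangle_E$ the mean of $w$ over $E$, and set $Q_r(t,x)=(t-r^4,t+r^4)\times B_r(x)$. The points of $\Omega_T$ fall into three classes.

- The *regular set* $\mathcal R$ is the largest open set on which $\rho$ agrees with a smooth positive function. We use this representative on $\mathcal R$. We define $v$ by (1.3) on $\mathcal R$, and $v=0$ elsewhere.
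- A point $(t,x)$ is a *vacuum point* if $\langle\rho(t)\rangle_{B_r(x)}\to0$ as $r\to0$.
- The remaining points form the *singular set* $\mathcal S$.

Let $\mathcal H^s$ be the Hausdorff measure for the distance $|x-x'|+|t-t'|^{1/4}$. In this distance $\Omega_T$ has dimension $d+4$.

**Theorem 2.1 (Partial regularity).** *Let $1\le m\le m_c$. Every weak solution satisfies $\mathcal H^d(\mathcal S)=0$. In particular, for every $t\in(0,T)$, the density $\rho(t)$ vanishes almost everywhere outside the open set $\mathcal R_t=\{x:(t,x)\in\mathcal R\}$.*

**Theorem 2.2 (Weak solutions are strong).** *Let $\frac32\le m\le m_c$ and let $\rho$ be a weak solution. Then $\rho v\in L^1(\Omega_T)$ and $\partial_t\rho+\operatorname{div}(\rho v)=0$. For $0<t_1<t_2<T$,*
$$\rho v\in L^1(t_1,t_2;W^{1,1}(\mathbb R^d)),\qquad \rho^2\in L^1(t_1,t_2;W^{4,1}(\mathbb R^d)),$$
*and, with $C=C(d,m)$,*
$$\int_{t_1}^{t_2}\!\!\int\big(|\partial_t\rho|+|D^4(\rho^2)|+\rho|\nabla v|\big)\le C\iint_{\Omega_T}\big(|\Delta\rho|^2+\chi^2\rho^{2m-2}\big)+C\int_{t_1}^{t_2}\frac{\|\rho_0\|_{L^1}\,dt}{\min\{t,T-t\}}.$$

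The order four is optimal. For $\chi=0$ the source-type solution has profile $c(1-|x|^2)_+^2$, whose square is not in $W^{5,1}$.

**Theorem 2.3 (Lagrangian flow).** *Let $\frac32\le m\le m_c$ and let $\rho$ be a weak solution. There are a Borel set $E$ of full $\rho_0$-measure, a Borel map $X:[0,T]\times E\to\mathbb R^d$ and a function $\ell:E\to[0,\infty)$ with the following properties.*

1. *For $x\in E$, the curve $t\mapsto X_t(x)$ is absolutely continuous on $[0,T]$ and starts at $x$. For all $t\in(0,T)$ it satisfies $(t,X_t(x))\in\mathcal R$ and $\dot X_t=v(t,X_t)$.*
2. *For $x,y\in E$ and $t\in[0,T]$,*
$$e^{-\ell(x)-\ell(y)}|x-y|\le|X_t(x)-X_t(y)|\le e^{\ell(x)+\ell(y)}|x-y|.$$
3. *Every narrowly continuous solution of $\partial_t\sigma+\operatorname{div}(\sigma v)=0$ with $0\le\sigma\le\rho$ is given by $\sigma(t)=(X_t)_\#\sigma(0)$. In particular, $\rho(t)=(X_t)_\#\rho_0$.*

**Remark 2.1.** In Theorems 2.2 and 2.3, the condition $m\ge\frac32$ serves only to ensure that $\chi\rho^{m-1}\mathbf 1_{\{\rho>0\}}\in L^2(\Omega_T)$. Both hold for smaller $m$ under this assumption.

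The free energy of (1.1) is $\mathcal F[\rho]=\int\big(\frac12|\nabla\rho|^2-\frac{\chi}{m-1}\rho^m\big)$.

**Theorem 2.4 (Finite dissipation).** *Let $\frac32\le m\le m_c$ and let $\rho$ be a weak solution with $\iint_{\Omega_T}\rho|v|^2<\infty$. Then $\mathcal H^{d-2}(\mathcal S)=0$ if $d\ge3$, and $\mathcal S=\emptyset$ if $d\le2$. Moreover,*
$$\mathcal F[\rho(t_2)]+\int_{t_1}^{t_2}\!\!\int\rho|v|^2=\mathcal F[\rho(t_1)]\qquad\text{for all }0<t_1<t_2<T. \tag{2.2}$$

The solutions built in [10] have finite dissipation; see Section 7.1.

We now turn to (1.2). For positive definite $A$, weak solutions are understood as in [10]. Both components are probability densities with finite second moment and the regularity of Definition 2.1, and the fourth-order terms are tested as in (2.1).

For $\kappa=\alpha=\beta=1$ the energy of the system is
$$\mathbf F[\rho,\eta]=\mathcal F[\rho+\eta]+(1-\omega)\int\rho\eta,\qquad\text{with } m=2,\ \chi=\tfrac12.$$
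It is finite as soon as $\rho+\eta\in H^1$, so each species may jump across an interface. The range $\omega<1$, where cross-adhesion is weaker than self-adhesion, is that of cell sorting. With $\mathcal W_2$ the Wasserstein distance, the JKO scheme with step $\delta$ is

$$(\rho^{k+1},\eta^{k+1})\in\operatorname{argmin}\Big\{\frac{\mathcal W_2^2(\rho,\rho^k)+\mathcal W_2^2(\eta,\eta^k)}{2\delta}+\mathbf F[\rho,\eta]\Big\}. \tag{2.3}$$

**Theorem 2.5 (Sharp segregation).**

1. *Let $A$ be positive definite, $\beta,\omega\in\mathbb R$ and $T>0$. There are probability densities $\rho_0,\eta_0\in C_c^\infty(\mathbb R^d)$ with disjoint supports such that no weak solution of (1.2) with these data satisfies $\rho\eta=0$ a.e. in $\Omega_T$.*
2. *Let $\kappa=\alpha=\beta=1$ and $\omega\le1$. Let $\rho_0,\eta_0$ be probability densities with finite second moment, $\rho_0\eta_0=0$ and $\rho_0+\eta_0\in H^1$. Then (2.3) is well defined, and its piecewise constant interpolants converge narrowly along a subsequence. For every limit $(\rho,\eta)$, the sum $\rho+\eta$ is a weak solution of (1.1) with $m=2$ and $\chi=\frac12$. Both species are transported by its flow, and $\rho(t)\eta(t)=0$ a.e. for every $t\ge0$.*

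### 2.1. Preliminaries

Unless stated otherwise, constants depend only on $d$ and $m$. Let $p_*=2+\frac4d$, so that $2m-2\le p_*$. If $B$ is $\mathbb R^d$ or a ball of radius between $\frac12$ and $1$, the Gagliardo–Nirenberg inequality gives

$$\int_B|w|^{p_*}\le C\|w\|_{L^1(B)}^{4/d}\|w\|^2_{H^2(B)},\qquad\|w\|_{H^2(B)}\le C\big(\|D^2w\|_{L^2(B)}+\|w\|_{L^1(B)}\big). \tag{2.4}$$

Hence weak solutions belong to $L^{p_*}(\Omega_T)$. They also conserve mass and belong to $C([0,T];L^2_{\rm loc})$.

Let $\mathcal M_x$ and $\mathcal M_t$ be the centred maximal operators in space and in time. For $w\in H^2_{\rm loc}$, almost every $x$ and all $r>0$, one has [7]

$$\big\langle|w-w(x)-\nabla w(x)\cdot(\,\cdot-x)|\big\rangle_{B_r(x)}\le Cr^2\sup_{s\le r}\langle|D^2w|\rangle_{B_s(x)}. \tag{2.5}$$

Suppose $w\ge0$. Averaging over the half ball where $\nabla w(x)\cdot(y-x)\le0$ gives $cr|\nabla w|\le w+Cr^2\mathcal M_x|D^2w|$. Optimising in $r$, we get

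$$|\nabla w|^2\le Cw\,\mathcal M_x|D^2w|. \tag{2.6}$$

On $\{\rho>0\}$ we set
$$g_0=|D^2\rho|+\frac{|\nabla\rho|^2}{\rho},\qquad f=|\chi|\rho^{m-1},\qquad g=g_0+f.$$
We set all three equal to zero on $\{\rho=0\}$, where $\nabla\rho$ and $D^2\rho$ vanish a.e. Thus $|\nabla\rho|^2\le\rho g$. We write $g[u]$ or $g_0[u]$ for the same expressions built from a function $u$.

If $w\ge0$ differs from a constant by an element of $H^2(\mathbb R^d)$, then (2.6) yields the inequality of Lions and Villani [24],

$$\|g_0[w]\|_{L^2}\le C\|\Delta w\|_{L^2}. \tag{2.7}$$

We always have $f^2\le\chi^2(1+\rho^{p_*})$, and $f^2\le\chi^2(\rho+\rho^{p_*})$ if $m\ge\frac32$. So $g\in L^2+L^\infty$ in general, and $g\in L^2(\Omega_T)$ if $m\ge\frac32$.

Integrating by parts, (2.1) becomes

$$\partial_t\rho=-\operatorname{div}\operatorname{div}\Sigma,\qquad\Sigma=\rho D^2\rho-\tfrac12|\nabla\rho|^2I+\chi\rho^mI,\qquad|\Sigma|\le C\rho g. \tag{2.8}$$

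On $\mathcal R$ we have $\operatorname{div}\Sigma=\rho v$.

Given $(t,x)$ and $r,h>0$, define

$$u(s,y)=h^{-1}\rho(t+\tau s,x+ry),\qquad\tau=r^4/h. \tag{2.9}$$

Then $u$ is a weak solution with parameter $\chi r^2h^{m-2}$, and $g[u]=r^2h^{-1}g$ at corresponding points.

We use two further known results.

**Linear estimate** (the interior form of the $L^p$ theory of [16]). Let $\frac12\le a\le2$ be Hölder continuous, $2\le p<\infty$ and $r<s$. If $z\in L^2_tH^2_x(Q_s)$ solves $\partial_tz+\partial_{ij}(a\,\partial_{ij}z)=\partial_{ij}F_{ij}$ with $F\in L^p(Q_s)$, then

$$\|z\|_{L^p_tW^{2,p}_x(Q_r)}\le C\big(\|F\|_{L^p(Q_s)}+\|z\|_{L^2(Q_s)}\big). \tag{2.10}$$

Here $C$ depends on $d,p,r,s$ and the Hölder norm of $a$.

**Superposition principle** [1, Theorem 3.4]. Let $\sigma\ge0$ be a narrowly continuous solution of $\partial_t\sigma+\operatorname{div}(\sigma v)=0$ with finite mass, where $v$ is Borel and $\iint\sigma|v|<\infty$. Then there is a measure on $C([0,T];\mathbb R^d)$, concentrated on absolutely continuous integral curves of $v$, whose time marginals are $\sigma(t)$.

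## 3. The local entropy inequality

For $h>0$ let $H_h(s)=s\log(s/h)-s+h$. It satisfies

$$(\sqrt s-\sqrt h)^2\le H_h(s)\le(s-h)^2/h. \tag{3.1}$$

**Proposition 3.1 (Local entropy inequality).** *Let $\rho$ be a weak solution, $0\le\psi\in C_c^\infty(\mathbb R^d)$ and $\lambda=\log(\rho/h)$. Then $\int\psi H_h(\rho)$ is absolutely continuous on $[0,T]$, and*

$$\frac d{dt}\int\psi H_h(\rho)+\int\psi|\Delta\rho|^2\le C\int_{\{\rho>0\}}g\Big(\psi f+(1+|\lambda|)|\nabla\rho||\nabla\psi|+\rho|\lambda||D^2\psi|\Big). \tag{3.2}$$

*Proof.* Let $\phi=c_d\exp(-\sqrt{1+|x|^2})$ have unit integral. Write $w_\varepsilon$ for the convolution in space of $w$ with $\varepsilon^{-d}\phi(\cdot/\varepsilon)$. We use two properties of $\phi$. It satisfies $|D^k\phi|\le C_k\phi$, and, being log-concave, it supports a Poincaré inequality [6]. For $\varepsilon<\frac12$ set
$$u=\rho_\varepsilon+\varepsilon,\qquad G=\big((g^2)_\varepsilon\big)^{1/2},\qquad R=\big((\rho^2)_\varepsilon\big)^{1/2}.$$
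In Steps 1 and 2, constants may depend on $\psi$, $h$ and the mass.

**Step 1: Pointwise bounds.** The Poincaré inequality gives
$$R^2\le\rho_\varepsilon^2+C\varepsilon^2(|\nabla\rho|^2)_\varepsilon\le u^2+C\varepsilon^2RG.$$
Hence $R\le C(u+\varepsilon^2G)$. Define
$$N=\frac{|D^2u|}u+\frac{|\nabla u|^2}{u^2}+1+\log^2u,\qquad W=G+1+u^{p_*/2}.$$
We bound $N$ in two ways.

- Since $|D^2u|\le G$ and $|\nabla u|^2\le\rho_\varepsilon g_\varepsilon\le uG$, we have $uN\le CW$.
- Since $\rho\ge0$, we have $|D^ku|\le C\varepsilon^{-k}u$ for $k=1,2$. Together with $\varepsilon\le u\le C\varepsilon^{-d}$, this gives $\varepsilon^2N\le C$.

Therefore

$$RN\le C(uN+\varepsilon^2NG)\le CW. \tag{3.3}$$

**Step 2: Passage to the limit.** The coefficients in (2.1) are integrable on $\Omega_T$, so translates of the kernel are admissible test functions. With $\zeta=\psi\log(u/h)$ we obtain
$$\frac d{dt}\int\psi H_h(u)=-\int I_\varepsilon,\qquad I_\varepsilon=(\rho\Delta\rho+\chi\rho^m)_\varepsilon\Delta\zeta+(\Delta\rho\nabla\rho)_\varepsilon\cdot\nabla\zeta.$$
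We have $|D^2\zeta|+|\nabla\zeta|^2\le CN$. Hölder's inequality and (3.3) give
$$|I_\varepsilon|\le C\big(RGN+R^{1/2}G^{3/2}N^{1/2}\big)\le CGW.$$

As $\varepsilon\to0$, the majorant $GW$ converges a.e. and in $L^1((0,T)\times\operatorname{supp}\psi)$. Its limit vanishes on $\{\rho=0\}$. On $\{\rho>0\}$, the integrand $I_\varepsilon$ converges a.e. to the same expression without mollification, with $\zeta=\psi\lambda$ differentiated by the chain rule. By the generalised dominated convergence theorem, the convergence holds in $L^1$. Also $\int\psi H_h(u(t))\to\int\psi H_h(\rho(t))$ for every $t$. Thus
$$\frac d{dt}\int\psi H_h(\rho)=-\int_{\{\rho>0\}}\big[\Delta\rho\,(\rho\Delta\zeta+\nabla\rho\cdot\nabla\zeta)+\chi\rho^m\Delta\zeta\big].$$

**Step 3: Conclusion.** Direct computation gives
$$\rho\Delta\zeta+\nabla\rho\cdot\nabla\zeta=\psi\Delta\rho+(2+\lambda)\nabla\rho\cdot\nabla\psi+\rho\lambda\Delta\psi,$$
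$$|\rho\Delta\zeta|\le C\big(\psi g+|\nabla\rho||\nabla\psi|+\rho|\lambda||D^2\psi|\big).$$
Since $|\chi|\rho^m=\rho f$ and $f\le g$, inequality (3.2) follows. ∎

## 4. An $\varepsilon$-regularity theorem

In this section $u$ is a weak solution on $[-1,1]$, and $g,f$ are built from $u$. We measure its distance from a constant $h$ by the excess
$$\mathsf E(h,r)=\sup_{|t|<r^4}\langle|u(t)-h|\rangle_{B_r}+r^2\langle|D^2u|^2\rangle_{Q_r}^{1/2}.$$
By (2.4),

$$\|u-h\|_{L^{p_*}(Q_1)}+\|u-h\|_{L^2_tH^2_x(Q_1)}\le C\,\mathsf E(h,1). \tag{4.1}$$

The rescaling $u(r^4t,rx)$ turns $\mathsf E(h,r)$ into $\mathsf E(h,1)$, and $\chi$ into $r^2\chi$.

### 4.1. Decay of the excess

**Lemma 4.1 (Caccioppoli inequality).** *Let $2<p\le p_*$ and $\Lambda\ge1$. There are $\chi_0,C>0$, depending also on $p$ and $\Lambda$, with the following property. If $|\chi|\le\chi_0$, $h\in[\frac12,2]$ and $\sup_{|t|<1}\langle u(t)\rangle_{B_1}\le\Lambda$, then*
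$$\mathsf E(h,\tfrac12)\le C\big(\|u-h\|_{L^2(Q_1)}+\|u-h\|_{L^p(Q_1)}^{p/2}+|\chi|\big).$$

*Proof.* Let $w=u-h$ and $\frac12\le r<s\le1$, and put $l=s-r$. Let $\zeta$ be a standard cut-off between $B_r$ and $B_s$, and $\psi=\zeta^2$. Applying (2.7) to the non-negative function $h+\zeta w$ gives
$$\int_{B_r}g_0^2\le C\int\psi|\Delta u|^2+C\int_{B_s}\big(l^{-2}|\nabla u|^2+l^{-4}w^2\big).$$

We estimate the right-hand side of (3.2) by Young's inequality, using
$$|\lambda||\nabla u|\le(gu\lambda^2)^{1/2},\qquad u^2(\lambda^2+\lambda^4)\le C(w^2+|w|^p),$$
and the interpolation inequality
$$l^{-2}\int_{B_s}|\nabla u|^2\le\delta\int_{B_s}|D^2u|^2+C_\delta l^{-4}\int_{B_s}w^2.$$
For every $\delta>0$ this yields
$$\frac d{dt}\int\psi H_h(u)+c\int_{B_r}g^2\le\delta\int_{B_s}g^2+C_\delta l^{-4}\int_{B_s}(w^2+|w|^p)+C_\delta\int_{B_s}f^2.$$
By (2.4) and the mass bound, $\int_{B_s}f^2\le C\chi^2\big(1+\int_{B_s}g^2\big)$.

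Multiply by a time cut-off that vanishes at $-s^4$ and equals one from $-r^4$ on. Its derivative is at most $C/l$, and we control the resulting term by (3.1). Set
$$Y(r)=\iint_{Q_r}g^2,\qquad Z=\iint_{Q_1}(w^2+|w|^p)+\chi^2.$$
Choosing first $\delta$ and then $\chi_0$ small, we arrive at
$$c\sup_{|t|<r^4}\int_{B_r}H_h(u)+Y(r)\le\tfrac12Y(s)+Cl^{-4}Z.$$

The iteration lemma [20, Lemma 6.1] gives $Y(\frac34)\le CZ$. Taking $r=\frac12$ and $s=\frac34$ then bounds the entropy by $CZ$ as well. Finally, (3.1) gives $w^2\le2(u+h)H_h(u)$, so $\big(\int_{B_{1/2}}|w|\big)^2\le C\int_{B_{1/2}}H_h(u)$. ∎

**Lemma 4.2 (Excess decay).** *There are $\theta\in(0,\frac14)$ and $\varepsilon_0,C_0>0$ with the following property. If $h\in[\frac34,\frac32]$ and $\mathsf E(h,1)+|\chi|\le\varepsilon\le\varepsilon_0$, then there is $h'$ with*
$$|h'-h|\le C_0\varepsilon,\qquad\mathsf E(h',\theta)+\theta^2|\chi|\le\theta^{1/2}\varepsilon.$$

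*Proof.* The constants $C_0$ and $\theta$ are fixed below, independently of the sequence that follows. Suppose the statement fails for solutions $u_k$ with parameters $\chi_k$, heights $h_k\to h$ and $\varepsilon_k\to0$.

By (4.1), the functions $w_k=(u_k-h_k)/\varepsilon_k$ are bounded in $L^{p_*}\cap L^2_tH^2_x(Q_1)$ by a universal constant. They solve
$$\partial_tw_k+h_k\Delta^2w_k=-\Delta\Big(\varepsilon_kw_k\Delta w_k+\frac{\chi_k}{\varepsilon_k}(u_k^m-h_k^m)\Big)+\operatorname{div}(\varepsilon_k\Delta w_k\nabla w_k).$$
The terms under the derivatives on the right tend to zero in $L^1(Q_1)$. By the Aubin–Lions–Simon lemma [30], a subsequence converges in $L^2(Q_1)$ to a solution of $\partial_tw+h\Delta^2w=0$. Interior estimates for this equation give a universal $C_0$ with
$$|w(0,0)|+\|\nabla_{t,x}w\|_{L^\infty(Q_{1/2})}\le C_0.$$

Set $h_k'=h_k+\varepsilon_kw(0,0)$. For large $k$ we have $\sup_{|t|<1}\langle u_k(t)\rangle_{B_{2\theta}}\le2$. We apply Lemma 4.1 at scale $2\theta$, with $\Lambda=2$ and $p=p_*$. The superlinear term is $O(\varepsilon_k^{p_*/2})=o(\varepsilon_k)$. Hence
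$$\limsup_k\varepsilon_k^{-1}\big(\mathsf E(h_k',\theta)+\theta^2|\chi_k|\big)\le C\big\langle|w-w(0,0)|^2\big\rangle_{Q_{2\theta}}^{1/2}+C\theta^2\le C_1\theta,$$
with $C_1$ universal. This is a contradiction if $C_1\theta<\theta^{1/2}$. ∎

### 4.2. Smoothness

We fix an exponent $q\in(1,2)$, with conjugate exponent $q'$, and define $\vartheta$ by $\frac1{q'}=\vartheta+\frac{1-\vartheta}{p_*}$. As $q\to2$ we have $\vartheta\to\frac2{d+4}$, and $\frac1{p_*}>\frac12-\frac2d$. So we can take $q$ close enough to $2$ that

$$q'<p_*,\qquad 2-q\le\vartheta\le\tfrac12,\qquad W^{2,q}(B_1)\subset L^{p_*}(B_1). \tag{4.2}$$

We also fix $\psi_*=\zeta^4$, where $0\le\zeta\in C_c^\infty(B_1)$ is positive on $\overline B_{1/2}$ and $\int\psi_*=1$. Note that $|D^2\psi_*|\le C\zeta^2\le C\psi_*^\vartheta$.

**Proposition 4.3 ($\varepsilon$-regularity).** *There are $\varepsilon_*,r_*\in(0,1)$ such that, if*
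$$\Big|\int\psi_*u(0)-1\Big|+\|g\|_{L^q(Q_1)}\le\varepsilon_*,$$
*then $|\chi|\le1$ and $u$ is smooth in $Q_{r_*}$. In that cylinder, $\frac12\le u\le2$ and $|\partial_t^jD^ku|\le C_{j,k}$.*

*Proof.* We write $\varepsilon$ for $\varepsilon_*$.

**Step 1: The local mass stays close to one.** Let $\mu(t)=\int\psi_*u(t)$ and $\gamma(t)=\|g(t)\|_{L^q(B_1)}$. Norms in this step are taken on $B_1$. The Poincaré inequality and $|\nabla u|^2\le ug$ give
$$\|u-\mu\|_{L^q}\le C\|\nabla u\|_{L^q}\le C\|u\|_{L^q}^{1/2}\gamma^{1/2}.$$
Hence $\|u\|_{L^q}\le C(\mu+\gamma)$, and

$$\|u-\mu\|_{L^{p_*}}\le C\|u-\mu\|_{W^{2,q}}\le C(\gamma+\sqrt{\mu\gamma}). \tag{4.3}$$

By (2.8) and Hölder's inequality,
$$|\mu'|\le C\gamma\,\big\|(\psi_*u)^\vartheta u^{1-\vartheta}\big\|_{L^{q'}}\le C\gamma\mu^\vartheta\|u\|_{L^{p_*}}^{1-\vartheta}\le C\gamma\mu^\vartheta(\mu+\gamma)^{1-\vartheta}.$$
As long as $\mu\le2$, the right-hand side is at most $C(\gamma+\gamma^{2-\vartheta})$. Since $2-\vartheta\le q$, its time integral is at most $C\varepsilon$. A continuity argument gives $|\mu-1|\le C\varepsilon$ on $[-1,1]$.

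**Step 2: The excess is small.** Step 1 gives
$$\sup_t\int_{B_{1/2}}u(t)\le C,\qquad\|u-1\|_{L^q_tL^{p_*}_x(Q_1)}\le C\sqrt\varepsilon.$$
We interpolate between $L^1$ and $L^{p_*}$ in space. Since $q'(1-\vartheta)\le q$, we obtain
$$\|u-1\|_{L^{q'}(Q_{1/2})}\le C\varepsilon^{(1-\vartheta)/2}\le C\varepsilon^{1/4}.$$
In particular $u\ge\frac12$ on at least half of $Q_{1/2}$, so $|\chi|\le C\|f\|_{L^q(Q_1)}\le C\varepsilon$. Lemma 4.1 at scale $\frac12$, with $p=q'>2$, now gives $\mathsf E(1,\frac14)\le C\varepsilon^{1/4}$.

**Step 3: Hölder continuity.** For $z\in Q_{1/8}$, the excess centred at $z$ with radius $\frac18$ is at most $C\varepsilon^{1/4}$. Iterating Lemma 4.2 gives constants $h_j$ with
$$|h_{j+1}-h_j|+\langle|u-h_j|\rangle_{Q_{\theta^j/8}(z)}\le C\varepsilon^{1/4}\theta^{j/2},\qquad h_0=1.$$
For small $\varepsilon$ the $h_j$ remain in $[\frac34,\frac32]$, so the iteration continues. By Campanato's criterion, $u$ is $\frac12$-Hölder continuous for the parabolic distance in $Q_{1/8}$, with a universal bound. Moreover $\frac12\le u\le2$ there.

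**Step 4: Higher derivatives.** By (2.8),
$$\partial_tu+\partial_{ij}(u\,\partial_{ij}u)=\Delta F,\qquad F=\tfrac12|\nabla u|^2-\chi u^m.$$
Let $M$ be the spatial maximal function of $D^2u$ restricted to a given cylinder inside $Q_{1/8}$. On a smaller cylinder, (2.5) and Step 3 give $|\nabla u|\le C(rM+r^{-1/2})$ for all small $r$. Optimising in $r$ yields $|\nabla u|^3\le C(1+M)$.

Thus $D^2u\in L^p$ implies $F\in L^{3p/2}$, and then $D^2u\in L^{3p/2}$ by (2.10), on smaller cylinders. Starting from $p=2$, we obtain interior bounds for $D^2u$ in every $L^p$ with $p<\infty$.

Suppose now that, for some $k\ge1$, the spatial derivatives up to order $k+1$ lie in every $L^p$. A difference quotient of a derivative of order $k-1$ solves the linear equation of (2.10) with $a=u$. By the Leibniz rule, its right-hand side $F_{ij}$ is bounded in every $L^p$. Hence the derivatives of order $k+2$ lie in every $L^p$.

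By induction all spatial derivatives are bounded in every $L^p$, and the equation gives the same for time derivatives. We choose the radii to decrease to a positive limit $r_*$, and conclude by Sobolev embedding. ∎

## 5. Partial regularity and strong solutions

*Proof of Theorem 2.1.* Let $(t,x)$ not be a vacuum point, and set $h_r=\int\psi_*(y)\rho(t,x+ry)\,dy$. There is $\bar h\in(0,1]$ such that $h_r\ge\bar h$ along a sequence $r\to0$. For these radii, rescale by (2.9) with $h=h_r$. Then $\int\psi_*u(0)=1$. For $k\ge2$, with $r'=r\bar h^{-1/4}$,
$$\iint_{Q_1}g[u]^k\le\bar h^{1-k}r^{2k-4-d}\iint_{Q_{r'}(t,x)}g^k.$$
If the right-hand side tends to zero, Proposition 4.3 shows that $(t,x)\in\mathcal R$. Therefore

$$\mathcal S\subset\Big\{z:\ \limsup_{r\to0}r^{2k-4-d}\iint_{Q_r(z)}g^k>0\Big\}. \tag{5.1}$$

Take $k=2$. Since $g^2\in L^1_{\rm loc}$, the usual Vitali covering argument shows that the set on the right is $\mathcal H^d$-null. In particular, every time slice of $\mathcal S$ is Lebesgue-null. Finally, $\rho(t)$ vanishes at almost every vacuum point. ∎

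From now on $m\ge\frac32$. Extend $g$ by zero for $t\notin(0,T)$, and define
$$\mathcal G=\big(\mathcal M_t\mathcal M_x(g^q)\big)^{1/q},\qquad\mathsf d(t)=\min\{t,T-t\},\qquad K=\mathcal G^2+\frac\rho{\mathsf d}.$$
Since $q<2$, both maximal operators are bounded on $L^{2/q}$. Hence

$$\|\mathcal G\|_{L^2(\Omega_T)}\le C\|g\|_{L^2(\Omega_T)}. \tag{5.2}$$

Let $\mathcal Z$ be the set of $(t,x)\in\mathcal R$ such that $\rho(t)\in H^2$ and $\mathcal M_x(g^q)\le\mathcal G^q<\infty$ at $(t,x)$. By Lebesgue differentiation in time, $\mathcal R\setminus\mathcal Z$ is null. So, by Theorem 2.1, $\rho=0$ a.e. outside $\mathcal Z$.

**Proposition 5.1 (Pointwise bounds).** *There is $\varepsilon_1\in(0,1)$ with the following property. For $(t,x)\in\mathcal Z$ set*

$$h=\rho(t,x),\qquad r=(\varepsilon_1h)^{1/2}K(t,x)^{-1/4},\qquad\tau=\frac{r^4}h=\frac{\varepsilon_1^2h}{K(t,x)}. \tag{5.3}$$

*Then the cylinder $\{|t'-t|<r_*^4\tau,\ |x'-x|<r_*r\}$ lies in $\mathcal R$. On it,*

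$$\frac h2\le\rho\le2h,\qquad|\partial_t^jD^k\rho|\le\frac{C_{j,k}\,h}{\tau^jr^k},\qquad f\le\frac{Ch}{r^2},\qquad|v|+r|\nabla v|\le\frac{Cr}\tau. \tag{5.4}$$

*Proof.* Since $\tau<\mathsf d(t)$, the function $u$ of (2.9) is defined on $[-1,1]$. We have $r^2\mathcal G/h\le\varepsilon_1$, and so $\|g[u]\|_{L^q(Q_1)}\le C\varepsilon_1$.

Let $b=\sqrt{u(0,\cdot)}$. It is continuous at the origin, with $b(0)=1$. For all $s\le1$,
$$\langle|\nabla b|^2\rangle_{B_s}\le\langle g[u](0)\rangle_{B_s}\le\varepsilon_1.$$
Summing the Poincaré inequality over dyadic balls gives $\|b-1\|_{L^2(B_1)}\le C\sqrt{\varepsilon_1}$. Hence $|\int\psi_*u(0)-1|\le C\sqrt{\varepsilon_1}$. For small $\varepsilon_1$ we may apply Proposition 4.3 and scale back. ∎

We now regard $r$ and $\tau$ as functions on $\mathcal Z$. Note that $\rho^2r^{-4}=\rho/\tau=\varepsilon_1^{-2}K$. The next lemma shows that derivatives do not concentrate outside $\mathcal R$.

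**Lemma 5.2 (Extension by zero).** *Let $F$ be locally Lipschitz on $\mathcal R$ and zero elsewhere. Assume that $F$ and $L$ are integrable on $(t_1,t_2)\times\mathbb R^d$.*

1. *If $|F|/r+|\nabla F|\le L$ a.e. on $\mathcal R$, then $F\in L^1(t_1,t_2;W^{1,1})$, with gradient $\mathbf 1_{\mathcal R}\nabla F$.*
2. *If $|F|/\tau+|\partial_tF|\le L$ a.e. on $\mathcal R$, then $F(\cdot,x)$ is absolutely continuous on $(t_1,t_2)$ for a.e. $x$, with derivative $\mathbf 1_{\mathcal R}\partial_tF$.*

*Proof.* Consider a line in a spatial coordinate direction on which $L$ is integrable, and on which almost every point of $\mathcal R$ lies in $\mathcal Z$ and satisfies the hypothesis. Almost every line is of this kind.

The line meets $\mathcal R$ in a union of open intervals. On each interval $F'$ is integrable, so $F$ has a limit at any finite endpoint $s_*$. By Proposition 5.1, $r_*r\le|s-s_*|$ at almost every point $s$ of the interval. Thus $|F(s)|\le C|s-s_*|L(s)$. As $|s-s_*|^{-1}$ is not integrable, the limit is zero.

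It follows that $F$ is absolutely continuous on the line, with derivative $\mathbf 1_{\mathcal R}F'$. This proves (1). The same argument in the time direction proves (2). ∎

*Proof of Theorem 2.2.* By (5.4), on $\mathcal Z$ we have
$$|D^k(\rho^2)|\le C_k\rho^2r^{-k},\qquad|D^k\Sigma|\le C_k\rho^2r^{-k-2}.$$
For $0\le k\le4$ we have $\rho^2r^{-k}\le\rho^2+CK$, which is integrable on $(t_1,t_2)\times\mathbb R^d$. Applying Lemma 5.2 repeatedly gives $\rho^2\in L^1_tW^{4,1}_x$ and $\Sigma\in L^1_tW^{2,1}_x$, with $\operatorname{div}\Sigma=\rho v$ on all of $\mathbb R^d$.

By (2.8), the continuity equation holds, and
$$|\partial_t\rho|+|D^4(\rho^2)|+\rho|\nabla v|\le CK\quad\text{a.e.}$$
The stated estimate follows from (5.2) and (2.7). Finally,
$$\rho|v|\le C\rho^{1/2}K^{3/4}\le C\big(\rho^2+\mathcal G^2+\rho^{5/4}\mathsf d^{-3/4}\big),$$
and the right-hand side is integrable on all of $\Omega_T$. ∎

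## 6. The Lagrangian flow

The bound $\rho|\nabla v|\le CK$ just fails to be integrable at $t=0$, so it would allow particles to split at the initial time. We improve it using the $H^1$ bound.

**Lemma 6.1 (Lipschitz bound for the velocity).** *There is a function $L\ge0$ on $\mathcal Z$ such that $\rho L\in L^1((0,T)\times B)$ for every ball $B$, and*

$$|v(t,x)-v(t,y)|\le\big(L(t,x)+L(t,y)\big)|x-y|\qquad\text{for }(t,x),(t,y)\in\mathcal Z. \tag{6.1}$$

*Proof.* Let $u$ be the rescaled solution of Proposition 5.1. All its derivatives are bounded on $Q_{r_*}$. By interpolation, its velocity at time zero is bounded in $C^1(B_{r_*})$ by
$$C\|\nabla u(0)\|_{C^3(B_{r_*})}\le C\min\big\{1,\|\nabla u(0)\|_{L^1(B_{r_*})}^{1/2}\big\}.$$
For a large constant $C$, define
$$L=\frac C\tau\min\Big\{1,\Big(\frac{r\,\mathcal M_x|\nabla\rho|}\rho\Big)^{1/2}\Big\}.$$
Scaling back, $|\nabla v(t,\cdot)|\le L(t,x)$ on $B_{r_*r}(x)$, and $|v(t,x)|\le r_*rL(t,x)$.

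If one of $x,y$ lies in the ball of the other, the gradient bound gives (6.1). Otherwise $|v(t,x)|\le L(t,x)|x-y|$ and $|v(t,y)|\le L(t,y)|x-y|$, which again gives (6.1).

Where $\mathcal G^2\ge\rho/\mathsf d$, we have $\rho L\le C\mathcal G^2$. Elsewhere $\tau$ is comparable to $\mathsf d$ and $r$ to $(\rho\mathsf d)^{1/4}$, so
$$\rho L\le C\,\mathsf d^{-7/8}\rho^{5/8}(\mathcal M_x|\nabla\rho|)^{1/2}.$$
This is integrable on $(0,T)\times B$, because $\rho$ and $\mathcal M_x|\nabla\rho|$ belong to $L^\infty_tL^2_x$. ∎

*Proof of Theorem 2.3.* Call an absolutely continuous integral curve $\gamma$ of $v$ on $[0,T]$ *admissible* if

- $(t,\gamma_t)\in\mathcal Z$ for a.e. $t$;
- $\ell(\gamma):=\int_0^TL(t,\gamma_t)\,dt<\infty$;
- $t\mapsto1/\tau(t,\gamma_t)$ is locally integrable on $(0,T)$.

**Step 1: Almost every curve is admissible.** Let $\sigma$ be as in statement (3). Theorem 2.2 shows that $\sigma=\rho$ is allowed, and that $\sigma v\in L^1$. Let $\Pi_\sigma$ be the measure given by the superposition principle. Its marginals are bounded by $\rho(t)$.

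The three conditions hold $\Pi_\sigma$-a.e. by Fubini's theorem. For the first, $\rho$ vanishes a.e. outside $\mathcal Z$. For the second, we use Lemma 6.1 and the fact that each curve is bounded. For the third, $\rho/\tau=\varepsilon_1^{-2}K$.

**Step 2: Admissible curves remain regular.** If $(t,\gamma_t)\in\mathcal Z$, the velocity bound in (5.4) keeps $\gamma$ inside the cylinder of Proposition 5.1 for $|t'-t|<c\,\tau(t,\gamma_t)$.

Suppose $(t_*,\gamma_{t_*})\notin\mathcal R$ for some $t_*\in(0,T)$. Then $1/\tau(t,\gamma_t)\ge c/|t-t_*|$ for a.e. $t$, which contradicts admissibility. Hence $\gamma$ stays in $\mathcal R$ on $(0,T)$, and solves the ODE classically there.

**Step 3: Uniqueness.** For admissible $\gamma,\tilde\gamma$ and any $s,t\in[0,T]$, inequality (6.1) and Gronwall's lemma give

$$|\gamma_t-\tilde\gamma_t|\le e^{\ell(\gamma)+\ell(\tilde\gamma)}|\gamma_s-\tilde\gamma_s|. \tag{6.2}$$

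So at most one admissible curve starts at each point. The disintegration of $\Pi_\rho$ with respect to the initial point therefore consists of Dirac masses. This defines $E$, $X$ and $\ell$.

Step 2 gives (1), and (6.2) gives (2). Since $\sigma(0)\le\rho_0$, the measure $\Pi_\sigma$ is concentrated on the same curves $X_\cdot(x)$. This gives (3). ∎

## 7. Solutions with finite dissipation

We need an estimate in the spirit of the Bernis inequalities [2, 21]. Constants in this section may also depend on $\chi$ and on the norm of $\rho$ in $L^\infty_t(L^1\cap L^2)$. Set
$$P=\frac{\chi m}{m-1}\rho^{m-1},\qquad\pi=\Delta\rho+P,\qquad\mathcal D(t)=\int\rho|v|^2,$$
so that $v=\nabla\pi$ on $\mathcal R$.

**Lemma 7.1 (Cubic estimate).** *For a.e. $t$, $\int(g^3+\rho^3)\le C(1+\mathcal D(t))$.*

*Proof.* Let $M=\mathcal M_x|D^2\rho|$. By (2.5), $\rho\le C(s^{-d/2}+s^2M)$ for all $s>0$, so $\rho\le CM^{d/(d+4)}$. Since $\frac12\le m-1\le1+\frac2d$, treating $\rho\le1$ and $\rho\ge1$ separately gives

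$$|P|\le\delta M+C_\delta\rho^{1/2}\qquad\text{for every }\delta\in(0,1). \tag{7.1}$$

For $n\ge1$ let $b(s)=s\min\{|s|,n\}$ and $\Phi(s)=s\,b(s)$. On $(0,\infty)$, the ratio $\Phi(s)/s^2$ is non-decreasing and $\Phi(s)/s^3$ is non-increasing. The sublinear map $\Delta\rho\mapsto M$ is bounded on $L^{3/2}$ and on $L^4$. Marcinkiewicz interpolation in Zygmund's form [32] therefore gives $\int\Phi(M)\le C\int\Phi(\Delta\rho)$, uniformly in $n$.

The quantities $U=\int\Phi(\pi)$ and $V=\int\Phi(M)$ are finite. By the last inequality and (7.1),
$$V\le CU+C\int\Phi(P),\qquad\int\Phi(P)\le C\delta^2V+C_\delta.$$

By (5.4), the field $b(\pi)\nabla\rho$ satisfies Lemma 5.2(1) with $L=CnK$. So its divergence has zero integral for a.e. $t$, which means
$$U=\int b(\pi)P-\int b'(\pi)\,v\cdot\nabla\rho.$$
We use (2.6) and the elementary inequalities
$$|b(\pi)P|\le\tfrac12\Phi(\pi)+8\Phi(P),\qquad b'(\pi)^2M\le4\big(\Phi(\pi)+\Phi(M)\big).$$
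They give
$$U+V\le C\delta^2V+C_\delta+C\mathcal D^{1/2}(U+V)^{1/2}.$$
Fixing $\delta$ small and letting $n\to\infty$, we get $\int M^3\le C(1+\mathcal D)$. To conclude, note that $g\le C(M+\rho^{1/2})$ and $\rho^3\le C(\rho+M^3)$. ∎

*Proof of Theorem 2.4.* By Lemma 7.1, $g\in L^3(\Omega_T)$. The claims on $\mathcal S$ follow from (5.1) with $k=3$.

Also $\mathcal G\in L^3$, so $\rho^3r^{-6}=CK^{3/2}$ is integrable away from $t=0$ and $t=T$. Let $e$ be the integrand of $\mathcal F$, and $J=\partial_t\rho\,\nabla\rho+\pi\rho v$. On $\mathcal R$ we have the classical identity
$$\partial_te=\operatorname{div}J-\rho|v|^2.$$
By (5.4),
$$|e|/\tau+|\partial_te|+|J|/r+|\nabla J|\le CK^{3/2},\qquad|J|\le C(\rho^3+K^{3/2}).$$
We apply Lemma 5.2(1) to $J$ and Lemma 5.2(2) to $e$, and integrate. By Theorem 2.1, $\mathcal F[\rho(t)]=\int_{\mathcal R_t}e$ for every $t\in(0,T)$. This proves (2.2). ∎

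### 7.1. Limits of the JKO scheme

Let $\chi>0$, and let $\frac32\le m<m_c$, or $m=m_c$ with subcritical mass. Take $\rho_0\in H^1$ with finite mass and second moment. We recall the following from [10, Section 4], where the mass is normalised by a rescaling.

The JKO scheme for $\mathcal F$ with step $\delta$ has minimisers $\rho^k$. Let $\mathcal T_k$ be the optimal map from $\rho^k$ to $\rho^{k-1}$, and $v^k=(\mathrm{id}-\mathcal T_k)/\delta$. Denote the piecewise constant interpolants by $\rho_\delta$ and $v_\delta$. On bounded time intervals:

- the $H^1$ norms, the second moments and $\iint\rho_\delta|v_\delta|^2$ are bounded;
- a subsequence of $\rho_\delta$ converges to a weak solution $\rho$, narrowly and uniformly in time, and strongly in $L^2_tH^1_x\cap L^m$;
- $\int\rho^kv^k\cdot\zeta=-\mathcal F'[\rho^k]\zeta$ for all $\zeta\in C_c^\infty(\mathbb R^d;\mathbb R^d)$.

Here $\mathcal F'[w]\zeta$ is the derivative of $\mathcal F[(\mathrm{id}+s\zeta)_\#w]$ at $s=0$. It is continuous in $w\in H^1\cap L^m$, and equals $\int\Sigma[w]:D\zeta$ when $w\in H^2$.

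Since $\operatorname{div}\Sigma=\rho v$, for $\zeta\in C_c^\infty(\Omega_T;\mathbb R^d)$ we obtain

$$\iint\rho_\delta v_\delta\cdot\zeta=-\int\mathcal F'[\rho_\delta]\zeta\,dt\longrightarrow\iint\rho v\cdot\zeta. \tag{7.2}$$

By Cauchy–Schwarz, the limit is at most $C(\iint\rho|\zeta|^2)^{1/2}$. Hence $\rho$ has finite dissipation.

Moreover, $\mathcal F[\rho(t)]\le\mathcal F[\rho_0]$, and $\mathcal F$ is lower semicontinuous along $\rho$. So $\mathcal F[\rho(t)]\to\mathcal F[\rho_0]$ as $t\to0$. As these solutions are global, (2.2) holds for all $0\le t_1<t_2$.

## 8. Segregation of two species

### 8.1. Positive definite coupling

*Proof of Theorem 2.5(1).* Constants here may depend on $\kappa$ and $\beta$.

**Step 1: Decoupling.** Suppose $\rho\eta=0$ a.e. The first and second derivatives of each species vanish a.e. on its zero set. Hence all cross terms in the weak formulation vanish. So $\eta$ and $\rho(t/\kappa)$ are weak solutions of (1.1) with $m=2$, and with $\chi=\frac12$ and $\chi=\frac\beta{2\kappa}$ respectively.

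**Step 2: A relative entropy estimate.** Let $u$ be either of these two solutions. With $\phi$ as in Section 3, set $\mathcal E(u)=\int u\log(u/\phi)$. The interpolation inequality $\|u\|_{L^2}\le C\|\Delta u\|_{L^2}^{d/(d+4)}$ and (2.7) give

$$\int ug\le C\big(1+\|\Delta u\|_{L^2}^{(2d+4)/(d+4)}\big). \tag{8.1}$$

The exponent here is less than two.

Let $\psi\uparrow1$ in (3.2) with $h=1$. The terms containing derivatives of $\psi$ vanish in the limit, because $u^2(1+|\log u|)^4\le C(u+u^{p_*})$. By (2.8), the derivative of $\int u\sqrt{1+|x|^2}$ is at most $C\int ug$. Adding these estimates and using (8.1), we find

$$\mathcal E(u(t))+\frac12\int_0^t\|\Delta u\|_{L^2}^2\le\mathcal E(u(0))+Ct. \tag{8.2}$$

**Step 3: The initial data.** Fix a probability density $b\in C_c^\infty(B_1)$, and let $\rho_0=\varepsilon^{-d}b(\cdot/\varepsilon)$. Choose $\zeta_\varepsilon\in C_c^\infty(\mathbb R^d;[0,1])$ vanishing on $B_{2\varepsilon}$, with $\int(1-\zeta_\varepsilon)\phi\le C\varepsilon^d$. Let $\eta_0=c_\varepsilon\zeta_\varepsilon\phi$, normalised to unit mass. Then
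$$\mathcal E(\eta_0)\le C\varepsilon^d,\qquad\mathcal E(\rho_0)\le C|\log\varepsilon|.$$

Assume there is a segregated solution with these data, and let $t\le\varepsilon^d\le T$. We have
$$\mathcal E(\eta)=\int\big(\eta\log(\eta/\phi)-\eta+\phi\big)\ge\int_{\{\eta=0\}}\phi.$$
So (8.2) gives
$$|B_1\cap\{\eta(t)=0\}|\le C\varepsilon^d,\qquad\int_0^{\varepsilon^d}\|\Delta\rho\|_{L^2}^2\le C|\log\varepsilon|.$$

By (2.8), (8.1) and Hölder's inequality in time, the second bound implies $\int_{B_1}\rho(t)\ge\frac12$ when $\varepsilon$ is small. This mass lies in $\{\eta(t)=0\}$. Hence, for a.e. $t\le\varepsilon^d$,
$$\tfrac12\le C\varepsilon^{d/2}\|\rho\|_{L^2}\le C\varepsilon^{d/2}\|\Delta\rho\|_{L^2}^{d/(d+4)}.$$
Thus $\|\Delta\rho\|_{L^2}^2\ge c\varepsilon^{-d-4}$. Integrating in time gives $c\varepsilon^{-4}\le C|\log\varepsilon|$, which is false for small $\varepsilon$. ∎

### 8.2. Degenerate coupling

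*Proof of Theorem 2.5(2).* We write $u=\rho+\eta$ and $u^k=\rho^k+\eta^k$.

**Step 1: Structure of the scheme.** Suppose $\rho^k\eta^k=0$. Every competitor in (2.3) satisfies
$$\mathcal W_2^2(\rho,\rho^k)+\mathcal W_2^2(\eta,\eta^k)\ge\mathcal W_2^2(u,u^k),\qquad\mathbf F[\rho,\eta]\ge\mathcal F[u].$$
The optimal plan from $u^k$ to $u$ is unique, and is induced by an a.e. injective map. Equality holds in the first inequality exactly when $\rho$ and $\eta$ are the images of $\rho^k$ and $\eta^k$ under this map. In that case $\rho\eta=0$, so equality holds in the second inequality too.

Hence minimisers exist. For each of them, $u^{k+1}$ minimises the scalar problem, and both species move by the same optimal map. By induction this holds for all $k$.

Section 7.1 therefore applies to $u_\delta$, with discrete velocities $v_\delta$. Since $\rho_\delta,\eta_\delta\le u_\delta$ move with the same velocities, they are tight and asymptotically equicontinuous in $\mathcal W_2$. Along a subsequence they converge narrowly, locally uniformly in time, to $\rho$ and $\eta$. The sum $u$ is a weak solution, and we call its velocity $v$.

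**Step 2: Strong convergence of the velocities.** As in [27], we deduce this from the energy identity. Fix $T>0$ and $\zeta\in C_c^\infty(\Omega_T;\mathbb R^d)$, and let $\zeta_k=\zeta(k\delta,\cdot)$. Compare $u^{k+1}$ with $(\mathrm{id}+\delta\zeta_k)_\#u^k$. Using the $H^1$ bound, we get
$$\mathcal F[u^{k+1}]+\frac\delta2\int u^{k+1}|v^{k+1}|^2\le\mathcal F[u^k]+\delta\,\mathcal F'[u^k]\zeta_k+\frac\delta2\int u^k|\zeta_k|^2+C\delta^2.$$
Sum over $k$ and let $\delta\to0$. By (7.2) and lower semicontinuity,
$$\mathcal F[u(T)]+\frac12\limsup_{\delta\to0}\iint u_\delta|v_\delta|^2\le\mathcal F[u_0]-\iint uv\cdot\zeta+\frac12\iint u|\zeta|^2.$$

Now let $\zeta\to v$ in $L^2(u\,dx\,dt)$, and use the energy identity on $[0,T]$. This gives $\limsup\iint u_\delta|v_\delta|^2\le\iint u|v|^2$. Together with (7.2), it implies
$$\limsup_{\delta\to0}\iint u_\delta|v_\delta-\zeta|^2\le\iint u|v-\zeta|^2\qquad\text{for every }\zeta\in C_c^\infty(\Omega_T;\mathbb R^d).$$
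The right-hand side can be made arbitrarily small, and $\rho_\delta\le u_\delta$. Therefore $\rho_\delta v_\delta\to\rho v$ in the sense of distributions. The same holds for $\eta$.

**Step 3: Segregation.** For $\varphi\in C_c^\infty(\mathbb R^d)$, Taylor's formula gives
$$\int\varphi\,(\rho^{k+1}-\rho^k)=\delta\int\rho^{k+1}v^{k+1}\cdot\nabla\varphi+O\Big(\delta^2\int u^{k+1}|v^{k+1}|^2\Big).$$
By Step 2, $\rho$ solves the continuity equation with velocity $v$, and so does $\eta$. Theorem 2.3(3) then gives
$$\rho(t)=(X_t)_\#\rho_0,\qquad\eta(t)=(X_t)_\#\eta_0.$$

The densities $\rho_0$ and $\eta_0$ are concentrated on disjoint Borel subsets of $E$. By Theorem 2.3(2), the Borel map $X_t$ is injective on $E$. So the images of these subsets are disjoint Borel sets, and $\rho(t)\eta(t)=0$ a.e. ∎

**Remark 8.1.** For $\kappa=\alpha=\beta=\omega=1$, system (1.2) says exactly that both species are transported by $v=\nabla(\Delta u+u)$. In this case Theorem 2.3 gives segregation for every weak solution $u$ and segregated initial data, however $u$ was constructed.
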